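\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\bJ}{\mathbf J}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The volume density determines symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Damek--Ricci spaces have no analogues in higher rank. A complete simply connected manifold with the volume density of a symmetric space $X$ is isometric to $X$, except that noncompact factors of rank one may be replaced by harmonic spaces. No homogeneity or curvature assumption is made.
\end{abstract}

\maketitle

The \emph{volume density} of a complete Riemannian manifold $M$ is the function $\omega$ on $TM$ whose restriction $\omega_x$ to $T_xM$ is the Jacobian of $\exp_x$. We say that $M$ \emph{has the density of} a symmetric space $X$ if for every $x\in M$ there is a linear isometry $L_x:T_xM\to T_oX$ with $\omega_x=\omega_o\circ L_x$ near the origin. If $X$ has rank one, $\omega_x$ is then radial, that is, $M$ is harmonic.

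The Lichnerowicz conjecture predicted that harmonic spaces are locally symmetric. Szab\'o \cite{Sz1} proved it for compact simply connected spaces. Damek and Ricci \cite{DR} disproved it in the noncompact case, and Heber \cite{He2} showed that theirs are the only homogeneous counterexamples. These examples display two phenomena. Some have exactly the density of a quaternionic hyperbolic space without being symmetric. The others realize multiplicities on the root system $BC_1$ that belong to no symmetric space.

Both phenomena are conceivable in every rank. The first is a case of the problem of recovering a metric from volumes \cite{GV,CH}. The second would give a geometric home to the hypergeometric functions of Heckman and Opdam \cite{HO}, which are defined for arbitrary multiplicities. The closest results that we know concern D'Atri spaces, those with $\omega(-v)=\omega(v)$. Irreducible homogeneous D'Atri spaces of higher algebraic rank are symmetric if they have nonpositive curvature \cite{He1} or are of Iwasawa type \cite{Dr}. D'Atri spaces of rank one without conjugate points are harmonic under continuity and boundedness assumptions \cite{KPP}.

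In this paper we prove that both phenomena are confined to rank one. In particular, \emph{a complete simply connected manifold with the density of an irreducible symmetric space of rank at least two, of compact or noncompact type, is isometric to that space} (Theorem~2). On the noncompact side no model is needed: it suffices that the density factor into hyperbolic sines along each ray (Theorem~1). Our results reduce the problem in arbitrary rank to harmonic spaces. We do not classify the harmonic factors.

As in the rank rigidity theorems \cite{Ba,EH}, we show that certain first integrals of the geodesic flow are parallel and apply the Berger--Simons theorem. The work lies in doing so without a sign on the curvature. Section~2 uses Green's limit solutions \cite{Gr}, determinant identities of the kind found in \cite{Kn}, and the finite-dimensionality observation of \cite{Ni}, to which we add a semialgebraic argument. Section~3 starts from an idea of Warner \cite{Wa} on the conjugate locus.

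\section{The first integrals attached to the density}

Throughout, $M$ is connected, complete and of dimension $n$. Along a geodesic $\gamma$ of any nonzero speed we use a parallel orthonormal frame. Jacobi fields are then the solutions in $\mathbb R^n$ of $Y''+RY=0$, and
\[
\Omega(Y,Z)=\ip{Y}{Z'}-\ip{Y'}{Z}
\]
is a symplectic form on the space of them. Let $Y_s$ be the matrix solution with $Y_s(s)=0$ and $Y_s'(s)=I$. Then
\[
\det Y_s(t)=(t-s)^n\,\omega\big((t-s)\gamma'(s)\big),\qquad Y_t(s)=-Y_s(t)^* .
\]

Put $\sigma(z)=\sin\sqrt z/\sqrt z$. We say that the density of $M$ \emph{factors} if for every $v\in TM$ there are real numbers $\kappa_1(v),\dots,\kappa_{n-1}(v)$ such that
\begin{equation}\label{fac}
\omega(tv)=\prod_{j=1}^{n-1}\sigma\big(\kappa_j(v)t^2\big)\qquad\text{for small }t>0 .
\end{equation}
Nothing is assumed about the dependence of the $\kappa_j$ on $v$.

The density of a symmetric space factors. Suppose that it has no Euclidean factor. Let $\fa$ be a Cartan subspace, $\Sigma^+$ the set of positive restricted roots, and $H(v)$ the point where the isotropy orbit of $v$ meets the closed Weyl chamber. Up to zeros, the $\kappa_j(v)$ are the numbers
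\begin{equation}\label{roots}
\varepsilon_\alpha\,\alpha(H(v))^2,\quad\text{repeated $m_\alpha$ times},\qquad\alpha\in\Sigma^+ .
\end{equation}
Here $m_\alpha$ is the multiplicity of $\alpha$, and $\varepsilon_\alpha$ is $1$ on the compact factors and $-1$ on the noncompact ones. The density of a Damek--Ricci space also factors. By \cite[Theorem~1]{DR}, its radial volume element is $(2\sinh\frac\rho2)^m(\sinh\rho)^k\,d\rho$.

\begin{proposition}\label{int}
Suppose that the density of $M$ factors. The functions $p_k=\sum_j\kappa_j^k$, $k\ge1$, are smooth on $TM$, are homogeneous polynomials of degree $2k$ on each tangent space, and are first integrals of the geodesic flow. The scalar curvature is constant. Along every geodesic the unordered numbers $\kappa_j=\kappa_j(\gamma')$ are constant, and
\[
\det Y_s(t)=f(t-s)\quad(s,t\in\mathbb R),\qquad f(\tau)=\tau^n\prod_j\sigma(\kappa_j\tau^2).
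\]
\end{proposition}

\begin{proof}
Every coefficient of $\log\sigma(z)=-\sum_{k\ge1}\zeta(2k)z^k/(k\pi^{2k})$ is nonzero. Hence $p_k(v)$ is a fixed multiple of the coefficient of $t^{2k}$ in the Taylor series of $\log\omega(tv)$, and the odd coefficients vanish. This gives the first two assertions, and also $p_1(v)=\Ric(v,v)$.

Let $c_j(s)$ be the coefficient of $\tau^j$ in $\log\omega(\tau\gamma'(s))$. From $Y_t(s)=-Y_s(t)^*$ we get $\omega(\tau\gamma'(s))=\omega(-\tau\gamma'(s+\tau))$. Thus $\sum c_j(s)\tau^j=\sum c_j(s+\tau)\tau^j$ as formal series in $\tau$. If $c_0,\dots,c_{j-1}$ are constant, the terms in $\tau^{j+1}$ give $c_j'=0$. So the $p_k$ are first integrals, and they determine the unordered $\kappa_j$.

In particular $(\nabla_v\Ric)(v,v)=0$. Polarizing, taking a trace and using the contracted Bianchi identity shows that the scalar curvature is constant. A metric with $(\nabla_v\Ric)(v,v)=0$ is real analytic by a theorem of Szab\'o \cite{Sz2}. So \eqref{fac} holds for all real $t$, and the last formula follows.
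\end{proof}

For a smooth function $p$ on $TM$, let $\partial p$ be its gradient along the fibre and $\nabla p$ its horizontal gradient. We call $p$ \emph{parallel} if $\nabla p=0$, that is, if $p$ is invariant under parallel transport. If $p$ is a first integral, then
\begin{equation}\label{ham}
J=\partial p(\gamma')\ \text{ is a Jacobi field, and }\ J'=-\nabla p(\gamma').
\end{equation}
Indeed, for each Jacobi field $Y$, the derivative $\ip{\nabla p}{Y}+\ip{\partial p}{Y'}$ of $p$ in the corresponding variation of $\gamma$ is independent of $t$. It therefore equals $\Omega(J,Y)$ for a unique Jacobi field $J$, which is \eqref{ham}.

\begin{proposition}\label{hol}
Let $M$ be simply connected, suppose that its density factors, and suppose that all $p_k$ are parallel. Then every non-Euclidean de Rham factor of $M$ is either symmetric of rank at least two or harmonic. The vectors tangent to the Euclidean factor are those with $p_2=0$.
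\end{proposition}

\begin{proof}
The density of a factor is the restriction of $\omega$, so it is invariant under parallel transport. If the holonomy group of an irreducible factor is transitive on the unit sphere, its density is radial. Otherwise the factor is symmetric of rank at least two, by the Berger--Simons theorem \cite{Si}.

The function $p_2\ge0$ is the sum of its restrictions to the factors. It has no nontrivial zero on an irreducible symmetric factor, whose Ricci tensor is definite. A nontrivial zero on a harmonic factor would give $\omega\equiv1$ there, and such a factor is flat by Ledger's formulas \cite[Chapter~6]{Be}.
\end{proof}

\section{Densities of noncompact type}

In nonpositive curvature, bounded Jacobi fields are parallel. Along a geodesic that merely has no conjugate points this is false: take the central Killing field along a horizontal line of the Heisenberg group. The exact form of the determinant restores the conclusion.

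\begin{proposition}\label{bdd}
Suppose that along a geodesic $\det Y_s(t)=f(t-s)$, where
\[
f(\tau)=\tau^r\prod_{j=1}^{n-r}\frac{\sinh a_j\tau}{a_j},\qquad r\ge1,\quad a_j>0 .
\]
Then every Jacobi field that is bounded on $\mathbb R$ is parallel.
\end{proposition}

\begin{proof}
Put $h=\sum a_j$. We write $\mathcal E$ for any quantity that is $O(e^{-c\tau})$ as $\tau\to+\infty$, for some $c>0$.

\emph{Step 1: the limit solutions.} For $s\ne t$, the symmetric matrix $A_s(t)=Y_s'(t)Y_s(t)^{-1}$ solves $A'+A^2+R=0$ and has trace $(f'/f)(t-s)$. Constancy of the Wronskian gives
\begin{equation}\label{wr}
Y_s(t)^*\big(A_u(t)-A_s(t)\big)Y_u(t)=Y_s(u)^* .
\end{equation}
Letting $u\to s$, we find $\partial_sA_s=(Y_sY_s^*)^{-1}>0$. For $s<t<u$, the matrix $A_s(t)-A_u(t)$ is invertible by \eqref{wr}. It is positive when $s$ and $u$ are close to $t$, hence always. So the monotone limits
\[
U^+=\lim_{s\to-\infty}A_s,\qquad U^-=\lim_{s\to+\infty}A_s
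\]
exist and solve the Riccati equation on $\mathbb R$. They satisfy $\tr U^\pm=\pm h$ and $D:=U^+-U^-\ge0$.

Let $J$ be a bounded Jacobi field. The Wronskian identity $Y_s^*(A_sJ-J')=J(s)$ gives
\[
|A_sJ-J'|^2(t)\le|J(s)|^2\,\tr\partial_sA_s(t)=-|J(s)|^2\,(f'/f)'(t-s).
\]
The right side tends to $0$ as $s\to\pm\infty$. Therefore
\begin{equation}\label{cen}
J'=U^+J=U^-J,\qquad J(t)\in\ker D(t)\quad\text{for all }t.
\end{equation}

Let $T$ solve $T'=U^+T$, $T(0)=I$. Put $g=(T^*T)^{-1}$ and $C(s,t)=\int_s^tg$. Reduction of order gives $Y_s(t)=T(t)C(s,t)T(s)^*$, so that
\begin{equation}\label{red}
A_s(t)-U^+(t)=T(t)^{*-1}C(s,t)^{-1}T(t)^{-1},\qquad \det C(s,t)=e^{-h(s+t)}f(t-s).
\end{equation}
In particular $B(\tau):=A_{-\tau}(0)-U^+(0)=C(-\tau,0)^{-1}$ is positive for $\tau>0$, and $\tr B(\tau)=r/\tau+\mathcal E$.

\emph{Step 2: removing the exponential error.} For a symmetric matrix $B$ put $\varphi_B(t)=\det(I+BC(0,t))$. By \eqref{red}, for each fixed $t$,
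\[
\varphi_{B(\tau)}(t)=e^{-ht}\,\frac{f(t+\tau)}{f(\tau)}=(1+t/\tau)^r+\mathcal E .
\]
The minors of $C(0,t)$ and the polynomials of degree at most $r$ span a finite-dimensional space of functions of $t$, which contains every $\varphi_B$. Choose $t_1,\dots,t_N$ so that the only function in this space vanishing at all $t_i$ is zero. The function
\[
\delta(x)=\min_{0\le B\le I}\ \sum_i\big(\varphi_B(t_i)-(1+xt_i)^r\big)^2
\]
is semialgebraic, and $\delta(1/\tau)=\mathcal E$. A semialgebraic function that decays faster than every power of $x$ as $x\downarrow0$ vanishes for small $x>0$ (see \cite[Chapter~2]{BCR}). Hence there are $x>0$ and $B\ge0$ such that
\[
\varphi_B(t)=(1+xt)^r\qquad\text{for all }t\in\mathbb R .
\]

Write $B=\xi\xi^*$ with $\xi:\mathbb R^k\to\mathbb R^n$ injective, and put
\[
G=\xi^*g\xi>0,\qquad K(t)=I+\int_0^tG .
\]
Then $\det K(t)=(1+xt)^r$. Since $C(-\tau,0)\ge(\tr B(\tau))^{-1}I$, we have $K(-\tau)\le-c_1\tau I$ for some $c_1>0$ and all large $\tau$. So every eigenvalue of $K$ changes sign, and this can happen only at $s_0=-1/x$. Thus $K(t)=\int_{s_0}^tG$. Comparing orders of vanishing at $s_0$ gives $k=r$.

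\emph{Step 3: $G$ is constant.} The mean $\overline G(t)=K(t)/(t-s_0)$ has constant determinant. As $t\to-\infty$ it is bounded below by a positive multiple of $I$, hence it is also bounded above. Choose $\tau_i\to\infty$ such that $\overline G(-\tau_i)$ converges to a positive matrix. Multiplying $\xi$ on the right by the inverse square root of the limit, we may assume that the limit is $I$. The means $\overline G(t)=(t-s_0)^{-1}\int_{s_0}^tG$ then have determinant $1$.

For every positive matrix $C$,
\begin{equation}\label{comp}
C^{-1}\ge\xi(\xi^*C\xi)^{-1}\xi^*,
\end{equation}
because multiplying the right side by $C^{1/2}$ on both sides gives an orthogonal projection. By \eqref{red} and \eqref{comp}, for fixed $t$ and large $i$,
\[
\frac{f'}{f}(t+\tau_i)-h=\tr\big(C(-\tau_i,t)^{-1}g(t)\big)\ge\tr\Big(\Big(\int_{-\tau_i}^tG\Big)^{-1}G(t)\Big).
\]
Multiplying by $\tau_i$ and passing to the limit, we get $\tr G(t)\le r$. So $\overline G(t)$ has determinant $1$ and trace at most $r$. By the inequality of arithmetic and geometric means, $\overline G\equiv I$. Hence $G\equiv I$.

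It follows that $P^+=\xi\xi^*$ is an orthogonal projection of rank $r$. By \eqref{comp}, $B(\tau)\ge P^+/\tau$, and the traces of the two sides differ by $\mathcal E$. Also $0=G'(0)=-2\xi^*U^+(0)\xi$. Thus
\[
A_{-\tau}(0)=U^+(0)+P^+/\tau+\mathcal E,\qquad P^+U^+(0)P^+=0 .
\]
Reversing the geodesic, we obtain an orthogonal projection $P^-$ of rank $r$ with
\[
A_{\tau}(0)=U^-(0)-P^-/\tau+\mathcal E,\qquad P^-U^-(0)P^-=0 .
\]

\emph{Step 4: comparing the two ends.} By \eqref{wr},
\[
\det\big(A_{-\tau}(0)-A_\tau(0)\big)=\frac{f(2\tau)}{f(\tau)^2}=c_2\tau^{-r}+\mathcal E,\qquad c_2>0 .
\]
Hence $\det\big(D(0)+z(P^++P^-)\big)=c_2z^r$ as polynomials in $z$. The semidefinite forms $D(0)$ and $P^++P^-$ thus have a positive sum. In a suitable basis they are diagonal, with entries $\lambda_i$ and $1-\lambda_i$, and $\prod_i(\lambda_i+z(1-\lambda_i))=z^r$. So $r$ of the $\lambda_i$ are $0$ and the others are $1$. This means that $\dim\ker D(0)=r$ and that $P^++P^-$ has rank $r$. Therefore $P^+=P^-$ and $P^+D(0)P^+=0$, so $\ker D(0)$ is the range of $\xi$.

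Finally let $J$ be a bounded Jacobi field and $e=J(0)$. By \eqref{cen}, $J=Te$ and $e$ lies in the range of $\xi$. The field $Z=T^{*-1}e$ has constant length $|e|$, because $G\equiv I$, and $\ip{Z}{J}=|e|^2$. Hence $|J(t)|\ge|J(0)|$ for all $t$. The origin of time was arbitrary, so $|J|$ is constant. Equality in the Cauchy--Schwarz inequality now gives $Z=J$. Since $J'=U^+J$ and $Z'=-U^+Z$, we conclude that $J'=0$.
\end{proof}

\begin{theorem}\label{neg}
Let $M$ be complete and simply connected. Suppose that for every $v\in TM$ there are numbers $a_1,\dots,a_{n-1}\ge0$ such that
\[
\omega(tv)=\prod_j\frac{\sinh a_jt}{a_jt}\qquad\text{for small }t>0,
\]
where factors with $a_j=0$ are read as $1$. Then all $p_k$ are parallel, and $M$ is a Riemannian product of a symmetric space and harmonic spaces.
\end{theorem}

\begin{proof}
Here $\kappa_j=-a_j^2$. The form $p_1=\Ric$ is nonpositive and has constant trace, so it is bounded on the unit tangent bundle. So is $p_k$, because $|p_k|\le|p_1|^k$. Since $p_k$ is a homogeneous polynomial of fixed degree on each tangent space, $\partial p_k$ is bounded there too. By Propositions \ref{int} and \ref{bdd}, the Jacobi field $\partial p_k(\gamma')$ is parallel along every geodesic. By \eqref{ham}, $\nabla p_k=0$, and Proposition~\ref{hol} applies.
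\end{proof}

\section{Densities of compact type}

In this section $M$ has the density of a symmetric space $X$ of compact type and rank $l$. Bounded Jacobi fields may now oscillate, and we use conjugate points instead.

For $v\in T_xM$ we write $H(v)$ for $H(L_xv)$. We differentiate $H$ only within a fixed tangent space, so no regularity of $L_x$ in $x$ is needed. Over the open chamber, $H:T_xM\to\fa$ is a Riemannian submersion. Its fibres are the principal isotropy orbits. Since $X$ has no Euclidean factor, such an orbit spans $T_xM$, and by analyticity so does each of its open pieces. Put $p_0(v)=|v|^2=|H(v)|^2$.

Call $v$ \emph{generic} if the numbers $\alpha(H(v))$, $\alpha\in\Sigma^+$, are nonzero and distinct. Call it \emph{integral} if in addition they lie in $\pi\mathbb Z$. Both properties depend only on the values $p_k(v)$. The generic vectors form an open subset of $TM$. Since $\Sigma$ is crystallographic, the positive multiples of integral vectors are dense in every tangent space.

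Let $\gamma$ have generic initial vector $v$, and let $\cJ$ be the span of the Jacobi fields $\partial p_k(\gamma')$, $0\le k\le n-1$. It contains $\gamma'$. The inner products $\ip{\partial p_j}{\partial p_k}(\gamma'(t))$ are continuous in $t$. They are also functions of $H(\gamma'(t))$, which takes only finitely many values because the $\kappa_j$ are constant. Hence they are constant. By Vandermonde's determinant, the gradients of the polynomials $\sum m_\alpha\alpha^{2k}$, $1\le k\le n-1$, span $\fa$ at $H(v)$. We conclude that
\begin{equation}\label{gram}
\dim\cJ=l,\qquad \cJ(0)=(\ker dH_v)^\perp,\qquad |J|\text{ is constant for }J\in\cJ .
\end{equation}

\begin{proposition}\label{ker}
If $v\in T_xM$ is integral, the kernel $N$ of $d(\exp_x)_v$ equals $\ker dH_v$.
\end{proposition}

\begin{proof}
For $y,z\in N$, let $Y,Z$ be the Jacobi fields that vanish at $0$ and have initial derivatives $y,z$. They also vanish at $1$. By constancy of $\Omega$, the map $z\mapsto Z'(1)$ identifies $N$ with the orthogonal complement of the image of $d(\exp_x)_v$. For $w\in T_xM$ define a bilinear form on $N$ by
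\[
S(w)(y,z)=\ip{(\nabla d\exp_x)_v(w,y)}{Z'(1)} .
\]
If $w\in N$, this expression is symmetric in $w$ and $y$. For every $w$ it is symmetric in $y$ and $z$. To see this, take the Jacobi fields $Y_\epsilon,Z_\epsilon$ with the same initial data along the geodesic with initial vector $v+\epsilon w$, and differentiate $\ip{Y_\epsilon(1)}{Z_\epsilon'(1)}=\ip{Y_\epsilon'(1)}{Z_\epsilon(1)}$ at $\epsilon=0$. Moreover $S(v)(y,z)=\ip{Y'(1)}{Z'(1)}$ is positive definite.

Expanding the Jacobian determinant gives
\[
\omega(v+\epsilon w)=c\,\epsilon^{\dim N}\det S(w)+O(\epsilon^{\dim N+1}),
\]
with $c\ne0$ independent of $w$. On the other hand, $\omega=\prod_\alpha(\sin\alpha(H)/\alpha(H))^{m_\alpha}$. Comparing the two expressions, we find $\dim N=\sum m_\alpha=n-l$ and
\[
\frac{\det S(w)}{\det S(v)}=\prod_{\alpha\in\Sigma^+}\left(\frac{\alpha(dH_vw)}{\alpha(H(v))}\right)^{m_\alpha}.
\]
Replace $w$ by $w-\lambda v$ and use $dH_vv=H(v)$. This shows that the quotients on the right are the eigenvalues of $S(w)$ relative to $S(v)$. Hence the rank of $S(w)$ is the sum of the $m_\alpha$ with $\alpha(dH_vw)\ne0$. In particular $S(w)=0$ if $dH_vw=0$.

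Put $\fb=dH_v(N)$. If $w\in N$, symmetry in $w$ and $y$ shows that the kernel of $S(w)$ contains $N\cap\ker dH_v$. So $S(w)$ has rank at most $\dim\fb$. Taking $w$ in general position in $N$, we see that at most $\dim\fb$ positive roots are nonzero on $\fb$. Their restrictions span $\fb^*$, so they form a basis of it.

Suppose that $\fb\ne0$. Then there are $b\in\fb$ and $\alpha\in\Sigma^+$ such that $\alpha(b)=1$ and all other positive roots vanish on $b$. Identifying $\fa$ with $\fa^*$, we have $\sum_{\beta\in\Sigma^+}\beta(b)\beta=\alpha$. The operator $\sum\beta\otimes\beta$ is a positive scalar on the span of each irreducible component of $\Sigma$. So $b$ is a nonzero multiple of $\alpha$, and $\ip{b}{H(v)}\ne0$. But for $w\in N$ the Gauss lemma gives $\ip{dH_vw}{H(v)}=\ip{w}{v}=0$. This contradiction shows that $N\subset\ker dH_v$, and the dimensions agree.
\end{proof}

\begin{proposition}\label{pos}
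If $M$ has the density of a symmetric space of compact type, then all $p_k$ are parallel.
\end{proposition}

\begin{proof}
The $p_k$ with $k\ge n$ are polynomials in the earlier ones. By \eqref{ham}, homogeneity and density, it is enough to prove that the fields in $\cJ$ have zero derivative at $0$ when $v=\gamma'(0)$ is integral. Let $\cJ^\Omega$ be the symplectic complement of $\cJ$.

\emph{Step 1: a local isometry translates $\gamma$.} By \eqref{ham} and \eqref{gram}, the map $(p_0,\dots,p_{n-1})$ has rank $l$ on the generic set, and so does its restriction to each tangent space. Its level set $\cN$ through $v$ is therefore a submanifold of $TM$, and the projection $\operatorname{pr}:\cN\to M$ is a submersion. The set $\cN$ consists of integral vectors and is invariant under the geodesic flow. Its tangent space at $\gamma'(s)$ consists of the pairs $(Z(s),Z'(s))$ with $Z\in\cJ^\Omega$.

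By Proposition~\ref{ker}, $\exp$ is locally constant on the fibres of $\operatorname{pr}$. So near any point of $\cN$ we can write $\exp=F\circ\operatorname{pr}$, with $F$ a smooth map between open subsets of $M$. Let $u$ lie in such a neighbourhood, and consider its geodesic $\gamma_u$ and the corresponding space $\cJ^\Omega$. For small $s$,
\begin{equation}\label{trans}
\gamma_u(s+1)=F(\gamma_u(s)),\qquad Z(s+1)=dF\,Z(s)\quad(Z\in\cJ^\Omega).
\end{equation}
The first identity gives $\gamma_u'(1)=dF\,u$. Since $\Omega(\gamma_u',Z)=0$, the product $\ip{Z}{\gamma_u'}$ is constant. As $Z(0)$ is arbitrary, we get $\ip{dF\,w}{dF\,u}=\ip{w}{u}$ for all $w$. The vectors $u$ over a given point contain an open piece of a principal orbit, so they span the tangent space. Hence $F$ is a local isometry.

\emph{Step 2: the monodromy is a shear.} Apply Step~1 at each $\gamma'(s)$. In a parallel frame along $\gamma$, the maps $dF:T_{\gamma(s)}M\to T_{\gamma(s+1)}M$ are given by one constant orthogonal matrix $Q$, and $R(s+1)=QR(s)Q^{-1}$. Therefore
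\[
(\mu Z)(s)=Q^{-1}Z(s+1)
\]
defines a symplectic transformation of the Jacobi fields. It fixes $\cJ^\Omega$ pointwise by \eqref{trans}. It fixes $\cJ$ pointwise because local isometries preserve the $p_k$. The image of $\nu=\mu-1$ is $\Omega$-orthogonal to its kernel, so it lies in $\cJ\cap\cJ^\Omega$. In particular $\nu^2=0$ and $\mu^q=1+q\nu$.

Let $\bJ(t)$ be the $n\times l$ matrix whose columns $J_i$ form an orthonormal basis of $\cJ$. There is an $l\times l$ matrix $E$ with $\nu Z=\sum E_{ij}\Omega(J_j,Z)J_i$. Hence, for integers $q$,
\[
Y_0(t+q)=Q^q\big(Y_0(t)+q\,\bJ(t)E\,\bJ(0)^*\big).
\]
Since $v$ is integral, $f(t)/t^l$ has period $2$. Taking determinants, we obtain for even $q$ and small $t>0$
\[
(1+q/t)^l=\det\big(I+qE\,\bJ(0)^*Y_0(t)^{-1}\bJ(t)\big).
\]
The coefficients of $q^l$ give
\begin{equation}\label{top}
\det E\cdot\det\big(t\,\bJ(0)^*Y_0(t)^{-1}\bJ(t)\big)=1 .
\end{equation}

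\emph{Step 3: expansion at $t=0$.} By \eqref{top}, $E$ is invertible. So the image of $\nu$ is all of $\cJ$, and $\cJ\subset\cJ^\Omega$. This says that $\bJ^*\bJ'$ is symmetric. It is also skew-symmetric, because $\bJ^*\bJ\equiv I$. Thus $\bJ^*\bJ'\equiv0$, and differentiation gives $\bJ^*R\bJ=\bJ'^*\bJ'$. From
\begin{align*}
tY_0(t)^{-1}&=I+\tfrac16t^2R(0)+O(t^3),\\
\bJ(t)&=\bJ(0)+t\bJ'(0)-\tfrac12t^2R(0)\bJ(0)+O(t^3)
\end{align*}
we find that the second determinant in \eqref{top} is
\[
1-\tfrac13t^2\sum_i|J_i'(0)|^2+O(t^3).
\]
It is constant in $t$, so $J_i'(0)=0$ for all $i$.
\end{proof}

\section{Spaces with the density of a symmetric space}

It remains to separate the two types and to recognize the factors.

\begin{proposition}\label{id}
Let $M$ be as in Proposition~\ref{hol}. Let $\Sigma$ be a root system spanning the dual of a Euclidean space $\fa$, with positive integer multiplicities $m_\alpha$ and signs $\varepsilon_\alpha$. Suppose that on one tangent space the $\kappa_j$ are given, up to zeros, by \eqref{roots}, where $H$ is any map onto the closed chamber with $|H(v)|=|v|$.

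Then the de Rham factors of $M$ correspond bijectively to the irreducible components of $\Sigma$. A component of rank at least two corresponds to a symmetric space with the same roots, multiplicities and sign. A component of rank one corresponds to a harmonic space with the density that this component defines.
\end{proposition}

\begin{proof}
There is no Euclidean factor, since $p_2$ has no nontrivial zero. Each factor carries data of the same kind as those in the statement. For a symmetric factor these are its restricted roots. For a harmonic factor we take the line $\mathbb R$, the map $v\mapsto|v|$, and the forms $t\mapsto|\kappa_j|^{1/2}t$, where $\kappa_j$ runs over the nonzero values on a unit vector. Let $\fa'$ be the orthogonal sum of these spaces, and $H'$ the resulting map onto the product of the closed chambers.

List the forms with their multiplicities and pad both lists with zeros. This gives $\alpha_1,\dots,\alpha_{n-1}$ spanning $\fa^*$ and $\alpha_1',\dots,\alpha_{n-1}'$ spanning $\fa'^*$. For each $v$ there is a permutation $\pi$ such that $(H,H')=(H(v),H'(v))$ satisfies
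\begin{equation}\label{match}
\alpha_j(H)=\alpha'_{\pi(j)}(H')\qquad\text{for all }j,
\end{equation}
and the signs attached to corresponding nonzero terms agree. For some $\pi$, the points $H(v)$ that occur with $\pi$ are Zariski dense in $\fa$. For this $\pi$, \eqref{match} defines the graph of a linear map $\fa\to\fa'$. The map is isometric because $|H(v)|=|H'(v)|$. Exchanging the roles of $\fa$ and $\fa'$ shows that their dimensions agree. So the two systems of forms are isometric, with their multiplicities and signs. Their decompositions into mutually orthogonal irreducible parts therefore correspond.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a simply connected Riemannian symmetric space, and let $M$ be a complete simply connected manifold with the density of $X$. Then $M$ is isometric to a product obtained from $X$ by replacing each irreducible factor of noncompact type and rank one by a harmonic space with the same density. If $X$ has no such factor, $M$ is isometric to $X$.
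\end{theorem}

\begin{proof}
Write $X=X_-\times X_+$, where $X_+$ is of compact type and $X_-$ has nonpositive curvature. Since $p_1=\Ric$, the Ricci tensor of $M$ has the same eigenvalues as that of $X$. The orthogonal projection $\Pi$ onto the sum of its positive eigenspaces is thus smooth, and $L_x$ maps its range onto $T_oX_+$. The positive $\kappa_j(u)$ determine $|\Pi u|$ up to finitely many possibilities. By continuity, $p(u)=\frac12|\Pi u|^2$ is a first integral.

Let $v\ne0$ and $w$ satisfy $\Pi v=0$ and $\Pi w=w$, and let $\gamma_\epsilon$ have initial vector $v+\epsilon w$. By \eqref{ham}, $J_\epsilon=\epsilon^{-1}\Pi\gamma_\epsilon'$ is a Jacobi field of constant length $|w|$. Each $\nabla_z\Pi$ exchanges the kernel and the range of $\Pi$, so \eqref{ham} also gives
\[
J_\epsilon(0)=w,\qquad\ip{J_\epsilon'(0)}{z}=-\ip{(\nabla_z\Pi)v}{w}.
\]
As $\epsilon\to0$ we obtain a bounded Jacobi field along $\gamma_0$ with the same initial data. All $\kappa_j(v)$ are nonpositive, so this field is parallel by Proposition~\ref{bdd}. Hence $\nabla\Pi=0$.

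By de Rham's theorem, $M=M_-\times M_+$, where $M_\pm$ has the density of $X_\pm$. The $p_k$ are parallel on $M_-$ by Theorem~\ref{neg} and on $M_+$ by Proposition~\ref{pos}. By Proposition~\ref{hol}, $L_x$ matches the Euclidean factors of $M$ and $X$. We remove them and apply Proposition~\ref{id}.

A simply connected irreducible symmetric space is determined up to isometry by its type and its restricted roots, with their lengths and multiplicities \cite[Chapter~X]{Hel}. This identifies the factors of rank at least two. A harmonic factor with the density of a compact space of rank one is compact by Myers's theorem. It is then symmetric by Szab\'o's theorem \cite{Sz1}, and it is identified in the same way.
\end{proof}

Theorem~\ref{neg} and Proposition~\ref{id} also exclude new multiplicities, since neither requires a symmetric model.

\begin{corollary}
Let $\Sigma$ be an irreducible root system of rank $l\ge2$ with positive integer multiplicities $m_\alpha$. Let $M$ be a complete simply connected manifold of dimension $l+\sum_{\alpha\in\Sigma^+}m_\alpha$. Suppose that each tangent space has a norm-preserving map $H$ onto the closed Weyl chamber such that
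\[
\omega(tv)=\prod_{\alpha\in\Sigma^+}\left(\frac{\sinh t\alpha(H(v))}{t\alpha(H(v))}\right)^{m_\alpha}\qquad\text{for small }t>0 .
\]
Then $M$ is a symmetric space of noncompact type with restricted roots $\Sigma$ and multiplicities $m_\alpha$.
\end{corollary}

The exception in Theorem~\ref{main} is necessary. The classification of H-type algebras \cite{BTV} gives the following numbers of nonsymmetric Damek--Ricci spaces with the density of a given noncompact space $X$ of rank one:
\[
\begin{array}{c|cccc}
X&\mathbb RH^q&\mathbb CH^q&\mathbb HH^q&\mathbb OH^2\\ \hline
\text{number}&0&0&\lfloor(q-1)/2\rfloor&0
\end{array}
\]
If $M$ is homogeneous, so are its de Rham factors. By Heber's theorem \cite{He2}, the harmonic factors in Theorems \ref{neg} and \ref{main} are then symmetric or Damek--Ricci spaces.

\end{document}
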